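\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\title{\bf POISSON STATISTICS OF CLOSEST RETURNS\\ WITHOUT DECAY OF CORRELATIONS.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We prove that the times and depths of the close approaches of an orbit to a typical point converge to a Poisson process, for every ergodic hyperbolic SRB measure, every non atomic ergodic hyperbolic equilibrium state of a H\"older potential, and every ergodic absolutely continuous measure with positive exponents. The same limit is obtained for the approaches of an orbit to its own initial point. The dimension is arbitrary, and we assume no tower, no rate of mixing and no condition on the measure of annuli.

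\section{INTRODUCTION.}

The visits of a chaotic orbit to a small set are expected to look like the successes in a long series of independent trials. This principle underlies the use of extreme value statistics for deterministic systems, and the estimation of dimensions from the close returns of a time series. It is usually justified by a quantitative mixing estimate, which has to be established anew for each class of systems. The purpose of this paper is to show that, at typical points, hyperbolicity and a local product structure of the measure are enough.

Let $f$ be a map of a metric space $(M,d)$ preserving an ergodic probability measure $\mu$. The closest approach to a point $x$ is measured by
$$
Z_n^x(y)=\max_{0\le j\le n}\big(-\log d(x,f^jy)\big).
$$
Collet [C] considered $C^2$ maps of the interval admitting a tower in the sense of Young [Y] whose return time has an exponential tail. For the absolutely continuous invariant measure $\mu$, with density $h$, he proved that for almost every $x$
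\begin{equation}\label{gumbel}
\lim_{n\to\infty}\mu\big(Z_n^x<s+\log n\big)=e^{-2h(x)e^{-s}} .
\end{equation}

This theorem has been extended in several directions. Expanding towers with polynomial tails are treated in [HNT]. Bruin and Todd [BT] used the Hofbauer extension to obtain the exponential law, with no growth condition, for $C^3$ multimodal maps with non flat critical points; by [FFT] this gives (\ref{gumbel}) for these maps. In higher dimension, the Poisson law for SRB measures was proved by Chazottes and Collet [CC] for towers with exponential tails and one dimensional unstable manifolds. Haydn and Wasilewska [HW] and P\`ene and Saussol [PS] allowed polynomial tails, but had to assume that thin annuli carry a negligible part of the measure of a ball. Bunimovich and Su [BS1], [BS2] obtained rates of convergence for large classes of systems with polynomial tails, and [DFL] treats systems with multiple exponential mixing.

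For measures other than SRB measures, the annuli are an obstacle even under uniform hyperbolicity. Pawelec, Urba\'nski and Zdunik [PUZ] overcame it for conformal systems. For non conformal systems with exponential mixing they obtained the exponential law only along a large set of radii. Buczolich and Seuret [BuS] recovered all radii when the dimension of the measure is large enough.

We remove both the quantitative hypotheses and the hypothesis on annuli. Let $M$ be a compact subset of a smooth Riemannian manifold of dimension $D$, let $f:M\to M$ be a Borel map, and let $\mu$ be an ergodic invariant probability measure {\sl without atoms}. We write $B(x,r)$ for the closed ball and $\Phi_x(r)=\mu(B(x,r))$, with $\Phi_x(r)=0$ for $r\le0$. The first hypothesis holds for every $C^{1+\alpha}$ map, and it also allows singularities.

\begin{itemize}
\item[\bf H1] {\sl There are $\alpha\in(0,1]$ and a function $K\ge1$ with $\log K\in L^1(\mu)$ such that, at almost every $y$, $f$ has a differential $Df_y$, measurable in $y$, with $\|Df_y\|\le K(y)$ and
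$$
d\big(f(\exp_yu),\exp_{fy}(Df_y\,u)\big)\le K(y)|u|^{1+\alpha}
$$
whenever $|u|\le1/K(y)$ and $\exp_yu\in M$.}
\end{itemize}

The other two hypotheses refer to an invertible ergodic extension $(\Omega,\sigma,\PP)$ of $(M,f,\mu)$ on a standard probability space, for instance the natural extension. We denote the factor map by $x_0$, put $x_n=x_0\circ\sigma^n$ for $n\in\mathbb Z$, and write $\EE$ for the expectation. For a measurable partition $\xi$ of $\Omega$ we put $\xi_n=\sigma^{-n}\xi$. The conditional measures on the atoms $\xi(\omega)$ and $\xi_n(\omega)$ are denoted by $\PP_\omega$ and $\PP^n_\omega$, so that $\sigma^n$ sends $\PP^n_\omega$ to $\PP_{\sigma^n\omega}$. Finally, $\Theta_n(\omega)$ is the diameter of the support of the law of $x_{-n}$ under $\PP_\omega$.

\begin{itemize}
\item[\bf H2] {\sl There is a measurable partition $\xi$ such that, after removal of a null set, each atom of $\xi$ is an at most countable union of atoms of $\xi_1$, and $\limsup_n n^{-1}\log\Theta_n<0$ almost surely.}

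\item[\bf H3] {\sl There is a measurable partition $\eta$ such that $\limsup_n n^{-1}\log d(x_n(\omega),x_n(\omega'))<0$ whenever $\omega'\in\eta(\omega)$. Moreover, for some set $R$ of positive measure, the image of $\PP|_R$ by $\omega\mapsto(\xi(\omega),\eta(\omega))$ is absolutely continuous with respect to a product of two finite measures.}
\end{itemize}

The atoms of $\xi$ and $\eta$ play the role of unstable and stable manifolds, and {\bf H3} is a weak form of local product structure. No constant is required to be uniform, and $\mu$ need not be mixing.

For a real number $n>0$, all the close approaches to $x$ are recorded by the point process on $[0,\infty)^2$
$$
\mathcal N_n^x(y)=\sum_{j\ge1}\delta_{\left(j/n,\ n\Phi_x(d(x,f^jy))\right)} .
$$
Our main results are the following.

\begin{theorem}\label{main}
Assume {\bf H1}--{\bf H3}. For $\mu$ almost every $x$, and for $y$ distributed according to any probability measure $\nu\ll\mu$, the process $\mathcal N_n^x$ converges in law as $n\to\infty$ to the Poisson process of unit intensity on $[0,\infty)^2$. The same limit holds as $r\to0$ if $n=1/\Phi_x(r)$ and $y$ is distributed according to $\mu$ conditioned on $B(x,r)$.
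\end{theorem}

In particular, the number of visits to $B(x,r)$ up to time $t/\mu(B(x,r))$ is asymptotically Poisson with mean $t$. The normalized entrance and return times are asymptotically exponential. These limits hold along all radii.

\begin{theorem}\label{examples}
The hypotheses {\bf H1}--{\bf H3} hold for an ergodic measure $\mu$ without atoms in each of the following cases.
\begin{itemize}
\item[(a)] $f$ is a $C^{1+\alpha}$ map of an interval or of a closed manifold, with an arbitrary critical set, and $\mu$ is absolutely continuous with all Lyapunov exponents positive.
\item[(b)] $f$ is a $C^{1+\alpha}$ diffeomorphism of a closed manifold, and $\mu$ is an SRB measure with no zero exponent.
\item[(c)] $f$ is a $C^{1+\alpha}$ diffeomorphism of a closed manifold, and $\mu$ is an equilibrium state of a H\"older potential with no zero exponent.
\end{itemize}
\end{theorem}

Case (c) contains the Gibbs measures of Axiom A diffeomorphisms in any dimension. It also contains the ergodic measures of maximal entropy of surface diffeomorphisms with positive entropy.

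If $n\Phi_x(r_n)\to\tau$, Theorem \ref{main} shows that the orbit avoids $B(x,r_n)$ up to time $n$ with a probability tending to $e^{-\tau}$. Lebesgue's differentiation theorem then gives the following statement, where $c_D$ is the volume of the Euclidean unit ball.

\begin{corollary}
Assume {\bf H1}--{\bf H3}, and that $\mu$ has a density $h$. For $\mu$ almost every $x$ and every real $s$,
$$
\lim_{n\to\infty}\mu\big(Z_n^x<s+D^{-1}\log n\big)=\exp\big(-c_Dh(x)e^{-Ds}\big).
$$
In particular (\ref{gumbel}) holds for every $C^{1+\alpha}$ map of the interval and every ergodic absolutely continuous invariant probability measure with positive exponent.
\end{corollary}

Zero exponents cannot be allowed in (b), and {\bf H3} cannot be dropped; see the end of section V. In contrast with several of the works quoted above, we obtain no error term.

Section II deals with rapid returns. Section III contains the main geometric step: thin annuli are always negligible, and this does not depend on the product structure. Theorem \ref{main} is proved in section IV by a coupling performed at a stopping time, and Theorem \ref{examples} is proved in section V. In section VI the reference point is the initial point of the orbit.

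\section{ESTIMATES FOR RAPID RETURNS.}

We begin with two facts which hold for any measure. The first is standard, see [BaS]. The second will turn almost sure properties into properties of most points of a small ball. Density arguments of this kind are used in [BT] and [PS].

\begin{lemma}\label{density}
(i) For almost every $x$ and all small $r$, we have $\Phi_x(r)\ge r^{D+2}$ and $\Phi_x(3r)\le|\log r|^3\,\Phi_x(r)$.

(ii) Let $N$ be an almost surely finite measurable function on $\Omega$. For almost every $x$,
$$
\PP\big(N>L,\ x_0\in B(x,r)\big)\big/\Phi_x(r)\longrightarrow0\qquad\text{as }(L,r)\to(\infty,0).
$$
\end{lemma}

\begin{proof}
Cover $M$ by the balls $B(z_i,\rho/2)$ centered on a maximal $\rho/2$-separated set. There are $O(\rho^{-D})$ of them, and the balls $B(z_i,7\rho)$ have bounded overlap. For $x\in B(z_i,\rho/2)$ we have $\Phi_{z_i}(\rho/2)\le\Phi_x(\rho)$ and $\Phi_x(6\rho)\le\Phi_{z_i}(7\rho)$. Hence
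$$
\mu\{x:\Phi_x(\rho)\le\rho^{D+1}\}=O(\rho),\qquad \mu\{x:\Phi_x(6\rho)>m^2\Phi_x(\rho)\}=O(m^{-2}).
$$
Taking $\rho=2^{-m}$, we obtain (i) from the Borel-Cantelli lemma.

Let $p_L(x)=\PP(N>L\mid x_0=x)$. The Besicovitch differentiation theorem, valid on Riemannian manifolds [F, 2.8--2.9], shows that for each integer $L$ the ratio in (ii) tends to $p_L(x)$ as $r\to0$, for almost every $x$. The ratio is non increasing in $L$, and $p_L\to0$ almost everywhere. This proves (ii).
\end{proof}

Hypothesis {\bf H3} will be used only through the next lemma.

\begin{lemma}\label{coupling}
Assume {\bf H2} and {\bf H3}. For almost every $\omega$ there are a probability density $\psi_\omega\in L^1(\PP)$ and a coupling $\Gamma_\omega$ of $\PP_\omega$ and $\psi_\omega\PP$, depending measurably on $\xi(\omega)$, such that $d(x_n(\omega'),x_n(\omega''))$ tends to zero exponentially fast for $\Gamma_\omega$ almost every $(\omega',\omega'')$. Moreover
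\begin{equation}\label{nontrivial}
\PP(\Theta_0>0)>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $j(\omega)$ be the first $j\ge0$ with $\sigma^j\omega\in R$, and let $\eta'$ be the partition according to the value of $(j(\omega),\eta(\sigma^{j(\omega)}\omega))$. Points in the same atom of $\eta'$ are still exponentially asymptotic. Since $\xi(\omega)$ is a function of $\xi(\sigma^j\omega)$, the law of $(\xi,\eta')$ on each set $\{j(\omega)=j\}$ is absolutely continuous with respect to a product measure. A measure with this property is absolutely continuous with respect to the product of its own marginals. Summing over $j$, we see that the law of $(\xi,\eta')$ under $\PP$ has a density $H$ with respect to the product of its marginals.

Choose $\omega'$ with law $\PP_\omega$, and then $\omega''$ according to the conditional measure of $\PP$ on $\eta'(\omega')$. The law of $\omega''$ has density $\psi_\omega=H(\xi(\omega),\eta'(\cdot))$. This defines $\Gamma_\omega$.

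If $\Theta_0=0$ almost surely, then $x_0(\omega')$ is constant under $\Gamma_\omega$. The pairs of points of $M$ with asymptotic orbits therefore have positive $\mu\times\mu$ measure. By Poincar\'e recurrence for $f\times f$, applied to the sets $\{d\ge1/k\}$, almost every such pair is on the diagonal. This is impossible since $\mu$ has no atom.
\end{proof}

We call a ball of center $z$ and radius $\rho$ {\sl regular} if $\mu\{y:|d(z,y)-\rho|\le t\}=O(t)$. Since $\Phi_z$ is monotone, this holds for Lebesgue almost every $\rho$. For a regular ball, the Borel-Cantelli lemma gives almost surely
\begin{equation}\label{boundary}
\inf_{n\in\mathbb Z}\,(1+n^2)\,|d(z,x_n)-\rho|>0 .
\end{equation}
We may assume that $1/K$ is smaller than the injectivity radius. Then {\bf H1} gives by induction
\begin{equation}\label{lip}
\max_{j\le m}d(f^jy,f^jy')\le K_m(y)\,d(y,y')\quad\text{if }K_m(y)\,d(y,y')\le1,\qquad K_m=\prod_{i<m}2K\circ f^i .
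\end{equation}

\begin{proposition}\label{recurrence}
Assume {\bf H1}, {\bf H2} and (\ref{nontrivial}). There are $c>0$ and a finite measurable function $N_0$ such that, for almost every $y$,
$$
\Phi_y(r)\le r^c\quad\text{for small }r,\qquad d(y,f^jy)\ge j^{-1/c}/N_0(y)\quad\text{for all }j\ge1 .
$$
\end{proposition}

\begin{proof}
Choose $\omega$ with law $\PP$ and $\omega'$ with law $\PP_\omega$, so that $\omega'$ also has law $\PP$. Let $U$ be a regular ball. By {\bf H2} and (\ref{boundary}), $\one_U(x_{-n})$ takes the same value at $\omega$ and $\omega'$ for all large $n$. If the process $(\one_U(x_n))$ has zero entropy, each of its terms is almost surely a function of the earlier ones. Then $\one_U(x_0)$ also takes the same value at $\omega$ and $\omega'$. Countably many regular balls separate the points of $M$. By (\ref{nontrivial}), one of them therefore gives a process of entropy $H>0$.

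Let $Q_m(y)$ be the set of points which have the same itinerary as $y$ with respect to this ball at times $0,\dots,m-1$. Put $C=2+\int\log(2K)\,d\mu$. By the ergodic theorem, (\ref{boundary}) and (\ref{lip}), we have $B(y,e^{-Cm})\cap M\subset Q_m(y)$ for almost every $y$ and all large $m$. The Shannon-McMillan-Breiman theorem gives $\mu(Q_m(y))\le e^{-Hm/2}$ for large $m$, and the first bound follows.

By the theorem of Ornstein and Weiss [OW], the first return time of $y$ to $Q_m(y)$ is $e^{Hm+o(m)}$ almost surely. For $j$ large and $m=\lceil2H^{-1}\log j\rceil$ we thus have $f^jy\notin Q_m(y)$, hence $d(y,f^jy)\ge e^{-C}j^{-2C/H}$. Almost no point is periodic, so the remaining values of $j$ are absorbed in $N_0$.
\end{proof}

\section{ESTIMATES FOR THIN ANNULI.}

In this section we assume only {\bf H1}, {\bf H2} and (\ref{nontrivial}).

\begin{theorem}\label{annuli}
For every $\kappa>0$ and almost every $x$,
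$$
\lim_{r\to0}\frac{\Phi_x(r-r^{1+\kappa})}{\Phi_x(r+r^{1+\kappa})}=1 .
$$
\end{theorem}

The idea is that a sphere of radius $r$ is too curved to contain a piece of the measure. We first linearize the dynamics on the atoms of $\xi$ in their most slowly contracted direction. The conditional measures may well lie on quadrics, but these quadrics turn out to be the same at all scales, so that very small spheres are not among them. A fixed proportion of the mass then leaves the annulus at each of a number of scales proportional to $|\log r|$. Iterating such a loss is a familiar device for self-similar and conformal measures, see [KLW] and [PUZ].

Since $\PP^1_\omega\ll\PP_\omega$, we have $\Theta_{n+1}(\sigma\omega)\le\Theta_n(\omega)$. By ergodicity, the number
$$
\chi=-\limsup_{n\to\infty}n^{-1}\log\Theta_n(\omega)>0
$$
is almost surely constant. It is finite, since otherwise (\ref{lip}) would give $\Theta_0=0$ almost surely. The essential diameter of $x_0$ on $\xi_n(\omega)$ is $\Theta_n(\sigma^n\omega)$. It is non increasing in $n$, and almost surely
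\begin{equation}\label{diam}
\Theta_n(\sigma^n\omega)\le e^{-\chi n+o(n)} .
\end{equation}
Indeed, given $\eps>0$, the set where $\Theta_j\le Ce^{-(\chi-\eps)j}$ for all $j$ has positive measure for large $C$, and its last visit before time $n$ occurs at time $n-o(n)$.

Let $A^n(\omega)$ be the product of the differentials of $f$ at $x_0(\omega),\dots,x_{n-1}(\omega)$, and $A=A^1$. We use the Oseledets theorem for possibly non invertible matrices over an invertible base ([FLQ], and [DF] for the tempered estimates), in the following form. The tangent space at $x_0(\omega)$ splits measurably as $E^-(\omega)\oplus E(\omega)\oplus E^+(\omega)$, according to the exponents smaller than, equal to and larger than $\chi$. A priori some of these spaces may be trivial. The splitting is invariant, and $A$ is bijective on $E$ and $E^+$. There are $\chi^-<\chi<\chi^+$ such that, almost surely, for all integers $i\le j$, the map $P=A^{j-i}(\sigma^i\omega)$ satisfies
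$$
\|P|_{E^-}\|\le e^{\chi^-(j-i)+o(m)},\quad \|(P|_E)^{\pm1}\|\le e^{\pm\chi(j-i)+o(m)},\quad \|(P|_{E^+})^{-1}\|\le e^{-\chi^+(j-i)+o(m)},
$$
where $m=\max(|i|,|j|)$. The projections of the splitting at $\sigma^i\omega$ have norm at most $e^{o(|i|)}$.

Fix $\chi'$ with $\chi<\chi'<\min(\chi^+,(1+\alpha)\chi)$. For large $n$ and $\PP_\omega$ almost every $\omega'$ we can define
$$
u_n(\omega,\omega')=\exp^{-1}_{x_{-n}(\omega)}x_{-n}(\omega'),\qquad |u_n|\le\Theta_n(\omega).
$$

\begin{lemma}\label{linear}
For almost every $\omega$ there is a function $\Delta(\omega,\cdot)\in L^\infty(\PP_\omega;E(\omega))$, not almost everywhere zero, such that
\begin{equation}\label{expansion}
u_n(\omega,\cdot)=\big(A^n(\sigma^{-n}\omega)|_E\big)^{-1}\Delta(\omega,\cdot)+O(e^{-\chi'n})\qquad\text{in }L^\infty(\PP_\omega).
\end{equation}
We have $\Delta(\sigma\omega,\sigma\omega')=A(\omega)\Delta(\omega,\omega')$ for $\PP^1_\omega$ almost every $\omega'$. For $\PP_\omega$ almost every $\omega'$, the essential oscillation of $\Delta(\omega,\cdot)$ on $\xi_k(\omega')$ tends to zero as $k\to\infty$.
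\end{lemma}

\begin{proof}
All estimates are in $L^\infty(\PP_\omega)$, with $\omega$ fixed. Put $A_{n,m}=A^{m-n}(\sigma^{-m}\omega)$ and $e_n=u_n-A_{n,n+1}u_{n+1}$. We have $|u_n|\le e^{-\chi n+o(n)}$ and $\log K(x_{-n}(\omega))=o(n)$. Hence {\bf H1} gives $|e_n|\le e^{-(1+\alpha)\chi n+o(n)}$ for $n\ge n_0(\omega)$. For $m>n\ge n_0$,
$$
u_n=A_{n,m}u_m+\sum_{j=n}^{m-1}A_{n,j}e_j .
$$
We project this identity on $E^-$, $E$ and $E^+$, and mark the components by $-$, $0$ and $+$. As $m\to\infty$, $A_{n,m}u_m^-$ tends to zero. The sequence $A_{0,m}u_m^0$ has increments at most $e^{-\alpha\chi m+o(m)}$, and we define $\Delta$ as its limit. We obtain
$$
u_n^-=\sum_{j\ge n}A_{n,j}e_j^-,\qquad u_n^0-A_{0,n}^{-1}\Delta=\sum_{j\ge n}A_{n,j}e_j^0,\qquad
u_n^+=A_{n_0,n}^{-1}u_{n_0}^+-\sum_{j=n_0}^{n-1}A_{j,n}^{-1}e_j^+ ,
$$
where the inverses are taken on $E$ or $E^+$. The first two sums are at most $e^{-(1+\alpha)\chi n+o(n)}$. The last expression is at most $e^{-\min(\chi^+,(1+\alpha)\chi)n+o(n)}$. This proves (\ref{expansion}).

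If $\Delta(\omega,\cdot)$ were zero, we would have $\Theta_n(\omega)=O(e^{-\chi'n})$, contrary to the definition of $\chi$. The equivariance follows from $u_{n+1}(\sigma\omega,\sigma\omega')=u_n(\omega,\omega')$. Finally, $\Delta(\omega,\cdot)$ is a uniform limit of Lipschitz functions of $x_{-m}$. The essential diameter of $x_{-m}$ on $\xi_k(\omega')$ is $\Theta_{m+k}(\sigma^k\omega')$, which tends to zero by (\ref{diam}) applied to $\sigma^{-m}\omega'$.
\end{proof}

Let $\mathcal P(\omega)$ be the space of real polynomials $q$ on $E(\omega)$ of degree at most two with $q(0)=0$, normed by the supremum on the unit ball. Let $\mathcal K(\omega)$ be the subspace of those $q$ for which $q(\Delta(\omega,\cdot))=0$ almost everywhere for $\PP_\omega$. We denote by $[q]_\omega$ the distance from $q$ to $\mathcal K(\omega)$.

\begin{lemma}\label{poly}
(i) For almost every $\omega$, all $n\ge0$ and all $q\in\mathcal P(\sigma^n\omega)$,
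$$
[q\circ A^n(\omega)]_\omega\le2\max\big(1,\|A^n(\omega)|_E\|\big)^2\,[q]_{\sigma^n\omega} .
$$
(ii) There are an integer $k\ge2$ and a set $G$ of positive measure with the following properties for $\theta\in G$. The error in (\ref{expansion}) at $\theta$ is at most $ke^{-\chi'n}$ for $n\ge k$. For every $q\in\mathcal P(\theta)$ there is a union $Y$ of atoms of $\xi_k$, with $\PP_\theta(Y)\ge1/k$, on which $|q(\Delta(\theta,\cdot))|\ge[q]_\theta/k$ almost everywhere.
\end{lemma}

\begin{proof}
Composition with $A(\omega)$ is an isomorphism from $\mathcal P(\sigma\omega)$ to $\mathcal P(\omega)$. By the equivariance of $\Delta$ and since $\PP^1_\omega\ll\PP_\omega$, the relation $q\circ A(\omega)\in\mathcal K(\omega)$ implies $q\in\mathcal K(\sigma\omega)$. Thus $\dim\mathcal K(\sigma\omega)\ge\dim\mathcal K(\omega)$. Since $\PP$ is invariant, equality holds almost surely. Composition with $A^n(\omega)$ therefore maps $\mathcal K(\sigma^n\omega)$ {\sl onto} $\mathcal K(\omega)$. The linear and quadratic parts of $q$ have norms at most that of $q$, and (i) follows.

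Fix a typical $\theta$ and $q$ with $[q]_\theta=1$. The function $q(\Delta(\theta,\cdot))$ is non zero on a set of positive $\PP_\theta$ measure. By the last part of Lemma \ref{linear}, it is essentially bounded away from zero on an atom of some $\xi_k$ of positive $\PP_\theta$ measure. As $\Delta(\theta,\cdot)$ is bounded, the same atom serves for all polynomials close to $q$. The unit sphere of $\mathcal P(\theta)/\mathcal K(\theta)$ is compact, so the properties in (ii) hold at $\theta$ for all large $k$. For given $k$, the existence of $Y$ is a closed condition on $q$ and can be tested on a countable dense family. The set of $\theta$ satisfying (ii) is thus measurable, and it has positive measure for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{annuli}]
We may assume $\kappa<1$. Fix $a>0$ with $5a<\min(\kappa,\chi'/\chi-1)$, and let $I_r$ be the set of integers $n$ such that
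$$
r^{1+2a}\le e^{-\chi n}\le r^{1+a}.
$$
For a tangent vector $v$ at $x_0(\omega)$, define $q_v\in\mathcal P(\omega)$ by $q_v(z)=\langle v,z\rangle+|z|^2$. Since $\Delta(\omega,\cdot)\ne0$ we have $[q_0]_\omega>0$, and $[q_v]_\omega\ge[q_0]_\omega-|v|$. Also $\|A^n(\omega)|_E\|\le r^{-1-2a-o(1)}$ for $n\in I_r$. By the ergodic theorem, (\ref{diam}) and Lemma \ref{poly}(i), there is therefore a measurable function $r_0>0$ such that, for $r<r_0(\omega)$:
\begin{itemize}
\item[(1)] $\sigma^n\omega\in G$ for at least $\PP(G)\,\#I_r/2$ integers $n\in I_r$;
\item[(2)] $\Theta_n(\sigma^n\omega)\le r$ for all $n\in I_r$;
\item[(3)] $[q_v\circ(A^n(\omega)|_E)^{-1}]_{\sigma^n\omega}\ge k\,r^{2+5a}$ for all $n\in I_r$ and $|v|\le4r$.
\end{itemize}
Fix $x\in M$ and a small $r$, and put
$$
\mathcal A=\{\omega:|d(x,x_0(\omega))-r|\le r^{1+\kappa}\},\qquad S_n=\{\omega:\PP^n_\omega(\mathcal A)>0\}.
$$
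The set $S_n$ is $\xi_n$ measurable and contains $\mathcal A$ up to a null set. We claim that for almost every $\omega\in\mathcal A$ with $r<r_0(\omega)$,
\begin{equation}\label{porous}
\PP^n_\omega(S_{n+k})\le1-1/k\qquad\text{if }n\in I_r\text{ and }\sigma^n\omega\in G .
\end{equation}

Let $y=x_0(\omega)$ and $\theta=\sigma^n\omega$. Let $v$ be the gradient of $d(x,\cdot)^2$ at $y$, so that $|v|\le4r$. On $B(x,3r)$ the Hessian of $d(x,\cdot)^2$ is twice the metric up to $O(r)$. Hence
$$
d(x,\exp_yu)^2-d(x,y)^2=\langle v,u\rangle+|u|^2+O(r^3)\qquad\text{for }|u|\le r .
$$
By (2) this applies to $u=\exp_y^{-1}x_0(\omega')=u_n(\theta,\sigma^n\omega')$, for $\PP^n_\omega$ almost every $\omega'$. Since $\theta\in G$, this vector is within $kr^{\chi'/\chi}$ of $z=(A^n(\omega)|_E)^{-1}\Delta(\theta,\sigma^n\omega')$. By the choice of $a$,
$$
d(x,x_0(\omega'))^2-d(x,y)^2=q_v(z)+O(r^3+r^{1+\chi'/\chi})=q_v(z)+o(r^{2+5a}),
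$$
with errors which depend only on $k$ and the manifold. By (3) and Lemma \ref{poly}(ii), we have $|q_v(z)|\ge r^{2+5a}$ almost everywhere on a union of atoms of $\xi_{n+k}$ of $\PP^n_\omega$ measure at least $1/k$. On the other hand, $d(x,x_0)^2$ varies by at most $4r^{2+\kappa}=o(r^{2+5a})$ on $\mathcal A$. These atoms therefore give measure zero to $\mathcal A$, which proves (\ref{porous}).

For each residue $i$ modulo $k$ define, with $0/0=0$,
$$
W_i(\omega)=\prod_{n\in I_r,\ n\equiv i}\frac{\one_{S_{n+k}}(\omega)}{\PP^n_\omega(S_{n+k})} .
$$
The factor of index $n$ is $\xi_{n+k}$ measurable, and its conditional expectation given $\xi_n$ is at most one. Let $n_*=\min I_r$, and let $X$ be the $\xi_{n_*}$ measurable set where $\PP^{n_*}_\omega(x_0\in B(x,3r))=1$. Successive conditioning gives
$$
\EE(\one_XW_i)\le\PP(X)\le\Phi_x(3r).
$$
Almost every $\omega\in\mathcal A$ with $r<r_0(\omega)$ lies in $X$, by (2). At such a point all the factors are at least one. By (1) and (\ref{porous}), one of the products $W_i$ has at least $\PP(G)\,\#I_r/(2k)$ factors larger than or equal to $k/(k-1)$. Since $\#I_r\sim a|\log r|/\chi$, this product is at least $r^{-b}$ for some constant $b>0$. Consequently
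$$
\PP(\mathcal A)\le k\,r^b\,\Phi_x(3r)+\PP\big(r_0\le r,\ x_0\in B(x,r+r^{1+\kappa})\big).
$$
The function $r_0$ does not depend on $x$. By Lemma \ref{density} with $N=1/r_0$, both terms are $o(\Phi_x(r+r^{1+\kappa}))$ for almost every $x$.
\end{proof}

\begin{remark}
Theorem \ref{annuli} applies to every ergodic measure of positive entropy of a $C^2$ diffeomorphism of a closed manifold, hyperbolic or not. Indeed the partition of [LS], recalled in section V, satisfies {\bf H2}. The entropy equals the conditional entropy of $\xi_1$ given $\xi$ by [LY], and this gives (\ref{nontrivial}).
\end{remark}

\section{PROOF OF THEOREM I.1.}

As in [HSV], the point is to show that starting in a small ball has no influence on the later visits. We cut the ball into atoms of the partitions $\xi_j$, stopping when the image of the atom belongs to a fixed set on which Lemma \ref{coupling} is uniform. Theorem \ref{annuli} shows that little is lost at the boundary of the ball, and that coupled orbits have the same visits. The visits occurring before the coupling has taken effect are excluded by Proposition \ref{recurrence}; this use of a recurrence rate comes from [PS].

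We call $x$ {\sl typical} if it satisfies Lemma \ref{density}(i), the first bound of Proposition \ref{recurrence}, and Theorem \ref{annuli} with $\kappa=1$. Fix such a point and a number $T\ge1$, and write
$$
\Phi=\Phi_x,\qquad V(y)=n\Phi(d(x,y)),\qquad J=\lceil(\log n)^2\rceil,\qquad \delta_n=e^{-(\log n)^{3/2}} .
$$
Since $\Phi$ is the distribution function of $d(x,\cdot)$, we have $\mu(V\le s)\le s/n$ for all $s\ge0$.

\begin{lemma}\label{cont}
The number
$$
\beta_n=\sup\big\{n\Phi(t+3\delta_n)-n\Phi(t-3\delta_n)\ :\ t\ge0,\ n\Phi(t-3\delta_n)\le T\big\}
$$
tends to zero. For $n>T$ and $0\le s\le T$ we have $|n\mu(V\le s)-s|\le\beta_n$.
\end{lemma}

\begin{proof}
The admissible values of $t$ tend to zero uniformly. If $t^2\ge3\delta_n$ we apply Theorem \ref{annuli}. Otherwise $n\Phi(t+3\delta_n)=O(n\delta_n^{c/2})$, which tends to zero. For the last statement, take $t=\sup\{t':n\Phi(t')\le s\}$. Both $s$ and $n\mu(V\le s)$ lie between $n\Phi(t-3\delta_n)$ and $n\Phi(t+3\delta_n)$.
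\end{proof}

Let $\mathcal G$ be the set of non negative $T$-Lipschitz functions on $[0,\infty)^2$ which vanish outside $[0,T]^2$. For $g\in\mathcal G$ and an integer $l\ge0$, put $g_l(t,s)=g(t+l/n,s)$ and
$$
F_{g,l}=\exp\Big(-\sum_{j>l}g\big(j/n,V(x_j)\big)\Big),\qquad F_g=F_{g,0}.
$$
Then $g_l\in\mathcal G$ and $F_{g,l}=F_{g_l}\circ\sigma^l$. Since $T$ is arbitrary, convergence to the Poisson process amounts to the convergence of the expectation of $F_g$, for the relevant initial law, to
$$
\Lambda(g)=\exp\Big(-\iint\big(1-e^{-g(t,s)}\big)\,dt\,ds\Big).
$$
All estimates below are uniform in $g\in\mathcal G$. The next lemma is a form of Eagleson's argument for changing the initial law, see [Z].

\begin{lemma}\label{eagleson}
For every probability density $\psi\in L^1(\PP)$ and all integers $k\ge1$, $l\ge0$,
$$
|\EE(\psi F_{g,l})-\EE F_g|\le\EE(\psi-k)_++\Big\|\frac1k\sum_{i<k}\psi\circ\sigma^{-i}-1\Big\|_1+O\Big(\frac{k(k+l)}n\Big),
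$$
where the implied constant depends only on $T$.
\end{lemma}

\begin{proof}
We have $\|F_{g,l}-F_g\|_1\le l\mu(V\le T)\le lT/n$. Moreover
$$
\|F_g\circ\sigma-F_{g,1}\|_1=\|F_g-F_{g_1}\|_1\le\sum_{1\le j\le Tn}\frac Tn\,\mu(V\le T)\le\frac{T^3}n .
$$
Thus $\overline F=k^{-1}\sum_{i<k}F_g\circ\sigma^i$ satisfies $\|F_{g,l}-\overline F\|_1=O((k+l)/n)$. Since $\psi\le k+(\psi-k)_+$, replacing $F_{g,l}$ by $\overline F$ costs at most the first and third terms. By invariance, $|\EE(\psi\overline F)-\EE F_g|$ is at most the second term.
\end{proof}

Given $\eps\in(0,1)$ and an integer $k$, consider the following conditions on $\omega$:
\begin{gather*}
\Theta_j(\omega)\le ke^{-j/k}\quad\text{for all }j\ge0,\\
\Gamma_\omega\big(d(x_j(\omega'),x_j(\omega''))\le ke^{-j/k}\text{ for all }j\ge0\big)\ge1-\eps,\\
\EE(\psi_\omega-k)_+\le\eps,\qquad\Big\|\frac1k\sum_{i<k}\psi_\omega\circ\sigma^{-i}-1\Big\|_1\le\eps .
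\end{gather*}
By {\bf H2}, Lemma \ref{coupling} and the mean ergodic theorem, almost every $\omega$ satisfies them for all large $k$. We fix $k=k(\eps)$ such that they hold on a $\xi$ measurable set $G_\eps$ of measure at least $1-\eps$. It is important that $G_\eps$ does not depend on $x$. For large $n$ we have $ke^{-j/k}\le\delta_n$ for all $j\ge J$.

The next lemma allows a small perturbation of the variables $V(x_j)$, which will be needed in section VI.

\begin{lemma}\label{atom}
There is $n_0=n_0(x,T,\eps)$ with the following property. Let $n\ge n_0$, $\omega\in G_\eps$, $g\in\mathcal G$, and let $V_j$ be measurable functions such that, $\PP_\omega$ almost everywhere,
\begin{equation}\label{sandwich}
n\Phi\big(d(x,x_j)-2\delta_n\big)\le V_j\le n\Phi\big(d(x,x_j)+2\delta_n\big).
\end{equation}
Then
$$
\Big|\int\exp\Big(-\sum_{j>J}g(j/n,V_j)\Big)\,d\PP_\omega-\EE F_g\Big|\le5\eps .
$$
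\end{lemma}

\begin{proof}
Let $(\omega',\omega'')$ have law $\Gamma_\omega$. With probability at least $1-\eps$, the points $x_j(\omega')$ and $x_j(\omega'')$ are within $\delta_n$ of each other for all $j>J$. In this case $V_j(\omega')$ and $V(x_j(\omega''))$ both lie between $n\Phi(t-3\delta_n)$ and $n\Phi(t+3\delta_n)$, where $t=d(x,x_j(\omega''))$. Either both exceed $T$, or they differ by at most $\beta_n$ and are at most $T+1$. The exponential in the statement, evaluated at $\omega'$, then differs from $F_{g,J}(\omega'')$ by at most
$$
\min\Big(1,\ T\beta_n\,\#\{1\le j\le Tn:V(x_j(\omega''))\le T+1\}\Big).
$$
The expectation of this quantity under $\psi_\omega\PP$ is at most $\eps+kT^2(T+1)\beta_n$. By Lemma \ref{eagleson},
$$
|\EE(\psi_\omega F_{g,J})-\EE F_g|\le2\eps+O(k(k+J)/n).
$$
The total error is $4\eps+o(1)$.
\end{proof}

\begin{proposition}\label{memory}
For almost every $x$ and every $T$, uniformly in $g\in\mathcal G$ and in the balls $B=B(x,r)$ with $n\mu(B)\le T$,
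$$
\EE\big(\one_B(x_0)F_g\big)=\mu(B)\,\EE F_g+o(1/n).
$$
\end{proposition}

\begin{proof}
By the ergodic theorem there is a finite measurable function $N_\eps$ such that, for every integer $m\ge N_\eps(\omega)$, the orbit of $\omega$ visits $G_\eps$ at some time in $[m,2m]$. We take a typical $x$ which satisfies Lemma \ref{density}(ii) for $N_0\circ x_0$ and for all $N_\eps$ with rational $\eps$. Note that the admissible radii $r$ tend to zero uniformly.

Fix $\eps$, and let $\tau(\omega)$ be the first $j\ge J$ with $\sigma^j\omega\in G_\eps$. For $J\le j\le2J$ put
$$
U_j=\{\omega:\tau(\omega)=j,\ \PP^j_\omega(x_0\in B)=1\}.
$$
These sets are disjoint and contained in $\{x_0\in B\}$ up to null sets, and $U_j$ is $\xi_j$ measurable. If $\tau(\omega)=j$, the essential diameter of $x_0$ on $\xi_j(\omega)$ is $\Theta_j(\sigma^j\omega)\le\delta_n$. Hence, by Lemmas \ref{density}(ii) and \ref{cont},
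\begin{equation}\label{fill}
0\le\mu(B)-\sum_j\PP(U_j)\le\PP(N_\eps>J,\ x_0\in B)+\Phi(r)-\Phi(r-\delta_n)=o(1/n).
\end{equation}

Suppose next that $x_0\in B$ and $V(x_i)\le T$ for some $1\le i\le3J$. Lemma \ref{density}(i) gives $d(x_0,x_i)\le2(T/n)^{1/(D+2)}$. By Proposition \ref{recurrence},
$$
N_0(x_0)\ge\tfrac12(3J)^{-1/c}(n/T)^{1/(D+2)},
$$
and the right hand side tends to infinity. By Lemma \ref{density}(ii) this event has probability $o(1/n)$. Outside it we have $F_g=F_{g,j+J}=F_{g_j,J}\circ\sigma^j$ on $U_j$. Conditioning on $\xi_j$, we get
$$
\EE\big(\one_B(x_0)F_g\big)=\sum_{j=J}^{2J}\int_{U_j}\Big(\int F_{g_j,J}\,d\PP_{\sigma^j\omega}\Big)d\PP(\omega)+o(1/n).
$$
By Lemma \ref{atom}, the inner integral is within $5\eps$ of $\EE F_{g_j}=\EE F_{g,j}=\EE F_g+O(J/n)$. Together with (\ref{fill}), this bounds the error in the proposition by $5\eps T/n+o(1/n)$. Since $\eps$ is arbitrary, the result follows.
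\end{proof}

We can now conclude. For $0\le s\le T$, the set $\{V\le s\}$ is an increasing union of balls to which Proposition \ref{memory} applies. With Lemma \ref{cont} we obtain, uniformly in $s$ and $g$,
\begin{equation}\label{level}
n\,\EE\big(\one_{\{V(x_0)\le s\}}F_g\big)=s\,\EE F_g+o(1).
\end{equation}
Fix $g\in\mathcal G$ and put
$$
\Lambda_l=\EE F_{g,l}=\EE F_{g_l},\qquad w_l(s)=1-e^{-g(l/n,s)},\qquad \gamma(t)=\int_0^T\big(1-e^{-g(t,s)}\big)ds .
$$
By stationarity, $\Lambda_{l-1}=\Lambda_l-\EE\big(w_l(V(x_0))F_{g_l}\big)$. We have $w_l(V)=-\int_0^Tw_l'(s)\one_{\{V\le s\}}\,ds$ and $|w_l'|\le T$. Using (\ref{level}) and integrating by parts, we get uniformly in $l\ge1$
$$
\Lambda_{l-1}=\Big(1-\frac{\gamma(l/n)}n\Big)\Lambda_l+o(1/n).
$$
Since $\Lambda_l=1$ for $l\ge Tn$, iteration gives
\begin{equation}\label{laplace}
\lim_{n\to\infty}\EE F_g=e^{-\int_0^T\gamma(t)\,dt}=\Lambda(g).
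\end{equation}
This proves Theorem \ref{main} for $\nu=\mu$. For $\nu\ll\mu$, apply Lemma \ref{eagleson} with $\psi=(d\nu/d\mu)\circ x_0$ and $l=0$, and let $n$ and then $k$ tend to infinity. For $\mu$ conditioned on $B(x,r)$, apply Proposition \ref{memory} with $n\mu(B)=1$. \qed

\section{PROOF OF THEOREM I.2.}

Hypothesis {\bf H1} holds in all three cases with a constant function $K$. It remains to find $\xi$ and $\eta$.

\medskip\noindent{\bf Case (a).} The construction follows the ideas of [L] and [LS]. We give the details because nothing is assumed about the critical set. A map of an interval extends to a map of a circle, so we may assume that $M$ is a closed manifold. Let $\Omega$ be the space of two sided orbits, with the natural extension $\PP$ of $\mu=h\vol$.

The integral of $\log|\det Df|$ is the sum of the exponents, so it is finite, and $\log\|Df^{-1}\|$ is integrable. Hence the local inverse of $f$ sending $x_{-n}$ to $x_{-n-1}$ is defined on a ball of radius $e^{-o(n)}$, with $C^{1+\alpha}$ norm $e^{o(n)}$. In Lyapunov norms it is a uniform contraction on a ball of radius $e^{-o(n)}$. Composing these maps gives the usual description of inverse branches. There is $\lambda>0$, and for almost every $\omega$ there is $\rho(\omega)>0$, such that each $f^n$ has a $C^1$ inverse branch $\varphi_n$ on the ball of radius $\rho=\rho(\omega)$ around $x_0$, with $\varphi_n(x_0)=x_{-n}$ and
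\begin{equation}\label{branch}
\|D\varphi_n\|\le\rho^{-1}e^{-\lambda n},\qquad\sup|\det D\varphi_n|\le2\inf|\det D\varphi_n| .
\end{equation}
Two $C^1$ inverse branches of $f^n$ on a connected open set either coincide or have disjoint images, since the set where they agree is open and closed.

Choose a small $\rho_0$ and an open regular ball $U$ of radius less than $\rho_0/2$ with $\PP(\rho\ge\rho_0,\ x_0\in U)>0$. Call an inverse branch of $f^n$ on $U$ {\sl good} if it satisfies (\ref{branch}) with $\rho=\rho_0$. Let $S$ be the set of $\omega$ such that $x_0\in U$ and, for each $n\ge0$, $x_{-n}=\varphi_n(x_0)$ for a good branch $\varphi_n$. Then $\PP(S)>0$. The sequence $(\varphi_n)$ divides $S$ into {\sl sheets}, each of which is mapped bijectively onto $U$ by $x_0$. Let $\zeta$ be the partition formed by the sheets and $\Omega\setminus S$, and put $\xi=\bigvee_{n\ge0}\sigma^n\zeta$. Then $\xi_1$ refines $\xi$. Almost every backward orbit meets $S$, so $\Theta_n$ decays exponentially.

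Fix $k\ge0$ and a typical $\omega\in S$. By (\ref{boundary}) and (\ref{branch}), $\omega$ has a connected open neighborhood $W$ in its sheet such that none of the sets $x_j(W)$, $j\le k$, meets $\partial U$, and such that $f^k$ is a diffeomorphism on $x_0(W)$. If $\sigma^jW$ meets a sheet, then $x_j(W)\subset U$, and $\sigma^jW$ is contained in that sheet by uniqueness of inverse branches. Thus $W\subset\xi_k(\omega)$. After removal of a null set, each sheet is therefore a countable union of atoms of $\xi_k$, for every $k$. For almost every $\omega$, some $\sigma^{-j}\xi(\omega)=\xi_j(\sigma^{-j}\omega)$ lies in a sheet, and taking $k=j+1$ proves {\bf H2}.

For {\bf H3}, we take $R=S$ and let $\eta$ be the partition according to the value of $x_0$. Since a sheet contains countably many atoms of $\xi$, it suffices to show that the law of $(\zeta,x_0)$ on $S$ is absolutely continuous with respect to $\PP_\zeta\times\vol$, where $\PP_\zeta$ is the law of $\zeta$.

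Fix $n$ and $L$. For a good branch $\varphi$ of $f^n$, put $p(\varphi)=\PP(S\cap\{\varphi_n=\varphi\})$. Remove from $S$ the points where $h(x_{-n})>L$ or $\vol(\varphi_nU)>Lp(\varphi_n)$. Their measure is at most $\epsilon_L=\mu(h>L)+\vol(M)/L$. For a Borel set $A\subset U$, the remaining points with $\varphi_n=\varphi$ and $x_0\in A$ have measure at most
$$
L\vol(\varphi A)\le2L\,\frac{\vol(\varphi U)\vol(A)}{\vol(U)}\le\frac{2L^2}{\vol(U)}\,p(\varphi)\vol(A).
$$
Therefore
$$
\PP\big(S\cap\{(\zeta,x_0)\in Y\}\big)\le\epsilon_L+\frac{2L^2}{\vol(U)}\,(\PP_\zeta\times\vol)(Y)
$$
for every set $Y$ determined by $\varphi_n$ and $x_0$. Since $\varphi_n$ determines the earlier branches and $n$ is arbitrary, the monotone class theorem extends this to all measurable $Y$. Applying it to a null set and letting $L\to\infty$ proves {\bf H3}.

\medskip\noindent{\bf Case (b).} We take $\Omega=M$ and use two results of Pesin theory, for which we refer to [BP]. The first is due to Ledrappier and Strelcyn [LS]. There is a measurable partition $\xi$, refined by $f^{-1}\xi$, such that for almost every $y$ the atom $\xi(y)$ lies in a forward image of a local unstable manifold and contains a neighborhood of $y$ in the unstable manifold. The atoms of $f^{-1}\xi$ also contain such neighborhoods, and {\bf H2} follows. The SRB property means that the conditional measures of $\xi$ are absolutely continuous with respect to the volume of the unstable manifolds.

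Let $R$ be the intersection, of positive measure, of a Pesin block with a small ball. The local stable manifold of each $y\in R$ meets a fixed transversal disc $\Sigma$ at one point $p(y)$. Let $\eta$ be the partition into the fibers of $p$ on $R$, and into points outside $R$. Its atoms lie in stable manifolds. The second result is the absolute continuity of the stable holonomy: for $z\in R$, the map $p$ sends the volume on $R\cap W^u_{\rm loc}(z)$ to a measure which is absolutely continuous on $\Sigma$. The intersection of $R$ with an unstable manifold is covered by countably many such sets. Hence the law of $(\xi,p)$ on $R$ is absolutely continuous with respect to the product of the law of $\xi$ and the volume of $\Sigma$. This is {\bf H3}.

\medskip\noindent{\bf Case (c).} Since $\mu$ is not carried by a periodic orbit, it has exponents of both signs. We use the coding of Sarig [S1], extended to all dimensions by Ben Ovadia [BO]. It provides a two sided countable Markov shift $(\Omega,\sigma)$ and a H\"older map $x_0:\Omega\to M$ with $x_0\circ\sigma=f\circ x_0$. This map is finite to one on a set carrying every invariant probability measure, and $\mu$ is the image of an ergodic measure $\PP$. Finite to one factors preserve entropy. Hence, as in [S2], $\PP$ is an equilibrium state of a bounded H\"older potential of finite pressure on a transitive component of the shift.

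These equilibrium states are described in [BzS]. We need the following consequence [S2, Corollary 3.2], applied to a power of the shift in the periodic case. For each symbol $e$ there is a constant $C_e$ such that $\PP([ww'])\le C_e\PP([w])\PP([w'])$ for all words $w$ ending with $e$ and all words $w'$, of lengths divisible by the period.

Let $\xi$ be the partition according to the coordinates $(\omega_i)_{i\le0}$, and $\eta$ the partition according to $(\omega_i)_{i\ge1}$. The contraction properties in {\bf H2} and {\bf H3} follow from the H\"older continuity of $x_0$, and the alphabet is countable. On a cylinder $R=\{\omega_0=e\}$ of positive measure, the law of $(\xi,\eta)$ is at most $C_e$ times a product measure. \qed

\begin{remark}
For the maps with singularities of Katok and Strelcyn, {\bf H1} holds with $K$ equal to $\|Df\|$ plus a multiple of a negative power of the distance to the singular set. The two results used in case (b) are proved in that setting in [KS]. Theorem \ref{main} therefore applies to the hyperbolic ergodic components of the smooth invariant measure of the billiards considered there, whatever their rate of mixing.
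\end{remark}

\begin{remark}
Let $f$ be the product of a hyperbolic automorphism of $\mathbb T^2$ and a rotation by an irrational $\vartheta$ such that $|\vartheta-p/q|<q^{-10}$ for infinitely many $p/q$. The volume is an ergodic SRB measure with one zero exponent, and {\bf H1}, {\bf H2} hold. Take $r=q^{-2}$ and $n=q^6$, so that $n\Phi_x(r)=c_3$. Up to time $n$, the last coordinate stays within $q^{-4}$ of an orbit of the rotation by $p/q$. The probability of entering $B(x,r)$ is thus $O(1/q)$, and the conclusion of Theorem \ref{main} fails at every $x$. See also [DL] for processes of positive entropy in which the occurrences of long words are strongly clustered.
\end{remark}

\section{STATISTICS OF RETURNS TO THE INITIAL POINT.}

We finally let the reference point be the initial point, and put
$$
Z_n(y)=\max_{1\le j\le n}\big(-\log d(y,f^jy)\big).
$$
The limit law of $Z_n$ was found in [C] for towers with exponential tails. Poisson versions were obtained in [DFL] under multiple exponential mixing, and in [HT] for interval maps which are exponentially mixing or have suitable first return maps.

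\begin{theorem}
Assume {\bf H1}--{\bf H3}. If $y$ is distributed according to any probability measure $\nu\ll\mu$, the process $\mathcal N_n^y(y)$ converges in law to the Poisson process of unit intensity on $[0,\infty)^2$. If moreover $\mu$ has a density $h$, then
$$
\lim_{n\to\infty}\nu\big(Z_n<s+D^{-1}\log n\big)=\int\exp\big(-c_Dh(y)e^{-Ds}\big)\,d\nu(y).
$$
\end{theorem}

\begin{proof}
We keep the notation of section IV and fix $g\in\mathcal G$. By Proposition \ref{recurrence} and Lemma \ref{density}(i), for almost every $y$ and large $n$ we have $n\Phi_y(d(y,f^jy))>T$ for all $1\le j\le2J$. It is therefore enough to study
$$
F^*=\exp\Big(-\sum_{j>2J}g\big(j/n,\ n\Phi_{x_0}(d(x_0,x_j))\big)\Big)=\exp\Big(-\sum_{j>J}g_J(j/n,V_j)\Big)\circ\sigma^J,
$$
where $V_j=n\Phi_{x_{-J}}(d(x_{-J},x_j))$.

Fix $\omega$ such that $x=x_0(\omega)$ is typical and satisfies (\ref{laplace}). Suppose that $n$ is large and $\sigma^J\omega\in G_\eps$. Then $d(x_{-J},x)\le\delta_n$ almost everywhere for $\PP_{\sigma^J\omega}$, and the triangle inequality gives (\ref{sandwich}). By Lemma \ref{atom}, $\EE(F^*\mid\xi_J)(\omega)$ is within $5\eps$ of the number $\EE F_{g_J}=\EE F_g+O(J/n)$ associated with the center $x$. This number tends to $\Lambda(g)$. Since $\PP(\sigma^{-J}G_\eps)\ge1-\eps$, dominated convergence gives
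$$
\limsup_{n\to\infty}\big\|\EE(F^*\mid\xi_J)-\Lambda(g)\big\|_1\le6\eps .
$$
Hence $\EE(F^*\mid\xi_J)\to\Lambda(g)$ in probability.

By (\ref{diam}), $x_0$ is measurable with respect to $\bigvee_j\xi_j$. For $\psi=(d\nu/d\mu)\circ x_0$, the martingale convergence theorem gives $\EE(\psi\mid\xi_J)\to\psi$ in $L^1$. Therefore
$$
\EE(\psi F^*)=\EE\big(\psi\,\EE(F^*\mid\xi_J)\big)+o(1)\longrightarrow\Lambda(g),
$$
which proves the first assertion.

As this holds for every $\nu\ll\mu$, the process $\mathcal N_n^y(y)$ is asymptotically independent of any fixed measurable function of $y$. If $\mu$ has density $h$, then $n\Phi_y(e^{-s}n^{-1/D})$ converges almost everywhere to $\tau(y)=c_Dh(y)e^{-Ds}$. The probability in the second assertion thus converges to the probability that a Poisson process independent of $y$ has no point in $[0,1]\times[0,\tau(y)]$. This probability is $\int e^{-\tau}d\nu$.
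\end{proof}

\section*{References.}
\begin{list}{}{\leftmargin=4em\labelwidth=3.5em\itemsep=1pt}
\item[{[BP]}] L.~Barreira, Ya.~Pesin. {\sl Nonuniform Hyperbolicity}. Cambridge University Press (2007).
\item[{[BaS]}] L.~Barreira, B.~Saussol. Hausdorff dimension of measures via Poincar\'e recurrence. Commun. Math. Phys. {\bf 219}, 443--463 (2001).
\item[{[BO]}] S.~Ben Ovadia. Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds. J. Mod. Dyn. {\bf 13}, 43--113 (2018).
\item[{[BT]}] H.~Bruin, M.~Todd. Return time statistics of invariant measures for interval maps with positive Lyapunov exponent. arXiv:0708.0379.
\item[{[BuS]}] Z.~Buczolich, S.~Seuret. Measures, annuli and dimensions. arXiv:2111.09379.
\item[{[BS1]}] L.~Bunimovich, Y.~Su. Poisson approximations and convergence rates for hyperbolic dynamical systems. arXiv:2103.05418.
\item[{[BS2]}] L.~Bunimovich, Y.~Su. Maximal large deviations and slow recurrences in weakly chaotic systems. arXiv:2208.03603.
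\item[{[BzS]}] J.~Buzzi, O.~Sarig. Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps. Ergod. Th. Dynam. Sys. {\bf 23}, 1383--1400 (2003).
\item[{[CC]}] J.-R.~Chazottes, P.~Collet. Poisson approximation for the number of visits to balls in non-uniformly hyperbolic dynamical systems. Ergod. Th. Dynam. Sys. {\bf 33}, 49--80 (2013).
\item[{[C]}] P.~Collet. Statistics of closest return for some non-uniformly hyperbolic systems. Ergod. Th. Dynam. Sys. {\bf 21}, 401--420 (2001).
\item[{[DFL]}] D.~Dolgopyat, B.~Fayad, S.~Liu. Multiple Borel-Cantelli lemma in dynamics and MultiLog law for recurrence. J. Mod. Dyn. {\bf 18}, 209--289 (2022).
\item[{[DL]}] T.~Downarowicz, Y.~Lacroix. The law of series. Ergod. Th. Dynam. Sys. {\bf 31}, 351--367 (2011).
\item[{[DF]}] D.~Dragi\v cevi\'c, G.~Froyland. H\"older continuity of Oseledets splittings for semi-invertible operator cocycles. arXiv:1603.01421.
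\item[{[F]}] H.~Federer. {\sl Geometric Measure Theory}. Springer (1969).
\item[{[FFT]}] A.~C.~M.~Freitas, J.~M.~Freitas, M.~Todd. Hitting time statistics and extreme value theory. Probab. Theory Relat. Fields {\bf 147}, 675--710 (2010).
\item[{[FLQ]}] G.~Froyland, S.~Lloyd, A.~Quas. Coherent structures and isolated spectrum for Perron-Frobenius cocycles. Ergod. Th. Dynam. Sys. {\bf 30}, 729--756 (2010).
\item[{[HW]}] N.~Haydn, K.~Wasilewska. Limiting distribution and error terms for the number of visits to balls in non-uniformly hyperbolic dynamical systems. arXiv:1402.2990.
\item[{[HSV]}] M.~Hirata, B.~Saussol, S.~Vaienti. Statistics of return times: a general framework and new applications. Commun. Math. Phys. {\bf 206}, 33--55 (1999).
\item[{[HNT]}] M.~Holland, M.~Nicol, A.~T\"or\"ok. Extreme value theory for non-uniformly expanding dynamical systems. Trans. Amer. Math. Soc. {\bf 364}, 661--688 (2012).
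\item[{[HT]}] M.~Holland, M.~Todd. On distributional limit laws for recurrence. arXiv:2401.13300.
\item[{[KS]}] A.~Katok, J.-M.~Strelcyn, with F.~Ledrappier and F.~Przytycki. {\sl Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}. Lecture Notes in Math. 1222, Springer (1986).
\item[{[KLW]}] D.~Kleinbock, E.~Lindenstrauss, B.~Weiss. On fractal measures and Diophantine approximation. Selecta Math. {\bf 10}, 479--523 (2004).
\item[{[L]}] F.~Ledrappier. Some properties of absolutely continuous invariant measures on an interval. Ergod. Th. Dynam. Sys. {\bf 1}, 77--93 (1981).
\item[{[LS]}] F.~Ledrappier, J.-M.~Strelcyn. A proof of the estimation from below in Pesin's entropy formula. Ergod. Th. Dynam. Sys. {\bf 2}, 203--219 (1982).
\item[{[LY]}] F.~Ledrappier, L.-S.~Young. The metric entropy of diffeomorphisms, I. Ann. Math. {\bf 122}, 509--539 (1985).
\item[{[OW]}] D.~Ornstein, B.~Weiss. Entropy and data compression schemes. IEEE Trans. Inform. Theory {\bf 39}, 78--83 (1993).
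\item[{[PUZ]}] \L.~Pawelec, M.~Urba\'nski, A.~Zdunik. Thin annuli property and exponential distribution of return times for weakly Markov systems. arXiv:1605.06917.
\item[{[PS]}] F.~P\`ene, B.~Saussol. Poisson law for some non-uniformly hyperbolic dynamical systems with polynomial rate of mixing. Ergod. Th. Dynam. Sys. {\bf 36}, 2602--2626 (2016).
\item[{[S1]}] O.~Sarig. Symbolic dynamics for surface diffeomorphisms with positive entropy. J. Amer. Math. Soc. {\bf 26}, 341--426 (2013).
\item[{[S2]}] O.~Sarig. Bernoulli equilibrium states for surface diffeomorphisms. arXiv:1107.3711.
\item[{[Y]}] L.-S.~Young. Statistical properties of dynamical systems with some hyperbolicity. Ann. Math. {\bf 147}, 585--650 (1998).
\item[{[Z]}] R.~Zweim\"uller. Mixing limit theorems for ergodic transformations. J. Theoret. Probab. {\bf 20}, 1059--1071 (2007).
\end{list}

\end{document}
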